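\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{remk}[prop]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tS}{\tilde{S}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Random coverage with equal shares:\\ exact thresholds for bottleneck matching\\ in three or more dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
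Let $X_1,X_2,\ldots$ be independent random points with law $\mu$ in a compact connected region $A$ of dimension $d\ge3$. Let $R_n$ be the least radius at which balls around $X_1,\ldots,X_n$ cover $A$, and let $W_n$ be the $\infty$-Wasserstein distance from their empirical measure to $\mu$. We prove that, almost surely, $W_n=R_n$ for all large $n$. We also prove that the length $M_n$ of the bottleneck matching between two independent samples equals the Hausdorff distance between them, with probability tending to one. The measure may have any positive continuous density, and $A$ may be a smoothly bounded domain, a convex polytope or a closed manifold.

These identities yield the sharp constant in the minimax matching theorem of Shor and Yukich, together with limiting distributions. For example, for uniform points in $[0,1]^d$, with $\theta_d$ the volume of the unit ball, $n\theta_dW_n^d/\log n\to2^{d-1}/d$ almost surely. If $d=3$, then $\Pr[\pi nM_n^3-\log n+\log\log n\le x]$ converges to $\exp(-12\pi^{-1/3}e^{-2x/3})$.
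\end{abstract}

\section{Introduction}

Place $n$ transmitters independently at random in a region $A$, each with range $r$. If $r$ is large enough, every location in $A$ is within range of some transmitter. Now ask for more: every location must be assigned to a transmitter within range, and each transmitter must serve exactly the fraction $1/n$ of the region. How much larger must $r$ be?

The least range that meets the first demand is the \emph{coverage threshold} $R_n$. Away from boundaries, its limiting distribution was found by Hall \cite{Hall} and Janson \cite{Janson}. Penrose \cite{P23} obtained limiting distributions and strong laws for smoothly bounded domains and for polytopes, where the boundary often determines the answer. See \cite{PH,PY} for later developments.

The least range that meets the second demand is the \emph{$\infty$-Wasserstein distance} $W_n$ between the empirical measure and the underlying law. It has two discrete relatives. In the \emph{minimax grid matching} problem the sample is matched to $n$ grid points so as to make the longest edge as short as possible. In the \emph{bottleneck matching} problem it is matched in the same way to a second sample; we write $M_n$ for the length of the longest edge. These quantities arise in the analysis of algorithms \cite{LS}, in empirical process theory \cite{SY,Talagrand}, in the study of sharp thresholds for random geometric graphs \cite{GRK}, and in error bounds for graph-based learning \cite{GGHS}.

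Their order of magnitude is classical. In the unit square it is $n^{-1/2}(\log n)^{3/4}$, by Leighton and Shor \cite{LS}. In the unit cube of dimension $d\ge3$ it is $(\log n/n)^{1/d}$, by Shor and Yukich \cite{SY}. These bounds were extended to Lipschitz domains in \cite{GS} and to closed manifolds in \cite{GGHS}. For $d\ge3$, the upper bounds are obtained by adding displacements over many scales, and they involve unspecified constants. We are not aware of an earlier result that identifies the constant for $d\ge 3$, or shows that $nW_n^d/\log n$ or $nM_n^d/\log n$ converges.

We shall show that, when $d\ge3$, the second demand costs nothing at all: \emph{almost surely, $W_n=R_n$ for all sufficiently large $n$}. Thus every asymptotic result about the coverage threshold, in the regions that we consider, is also a result about optimal transport. In particular, the constant in the Shor--Yukich theorem is dictated by the one- and two-dimensional faces of the cube.

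We shall also prove the two-sample version of this identity. With probability tending to one, the bipartite random geometric graph acquires a perfect matching at the very radius at which it loses its last isolated vertex. From this we derive the limiting distribution of $M_n$.

Some related results deserve mention. For bipartite graphs with independent edges, the link between isolated vertices and perfect matchings goes back to Erd\H{o}s and R\'enyi \cite{ER}. Hitting-time theorems for one-colour random geometric graphs were proved in \cite{BBKMW,MPW}. In that model any two nearby points may be paired, whereas with two colours a local surplus of one colour must be carried away. This is why the two-colour statement fails in the plane. The one-sided Hausdorff distance between two samples was studied in \cite{HPY}.

For transport costs with a finite exponent, see \cite{AST,GT}. Invariant matchings and allocations whose tails have the same exponential order as a hole probability are constructed in \cite{HPPS,MT,ESY}.

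\section{Definitions and notation}

The following data are fixed for the whole paper.
\begin{itemize}
\item A complete smooth Riemannian manifold $\cM$ of dimension $d\ge3$, with geodesic distance $\dist$. The main example is $\cM=\R^d$.
\item A non-empty compact connected set $A\subset\cM$ with \emph{convex corners}, in the following sense. For each $x\in A$ there is a $C^1$ diffeomorphism $\phi$ from a neighbourhood $U$ of $x$ onto an open subset of $\R^d$, such that $\phi(x)$ is the origin $o$ and $\phi(A\cap U)=\cK\cap\phi(U)$. Here $\cK$ is a closed convex polyhedral cone with non-empty interior, possibly $\R^d$.
\item A probability measure $\mu$ on $A$ whose density $f$ is continuous and strictly positive on $A$.
\item Independent random points $X_1,Y_1,X_2,Y_2,\ldots$, each with law $\mu$.
\end{itemize}
Examples of such sets $A$ are the closure of a bounded domain with $C^1$ boundary, a convex polytope, a solid cylinder, a sphere and a torus.

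For $x\in A$, $S\subset A$ and $r>0$, put
\[
B(x,r):=\{y\in A:\dist(x,y)<r\},\qquad S^r:=\bigcup_{x\in S}B(x,r),\qquad m_r(x):=\mu(B(x,r)).
\]
Balls are thus open subsets of $A$. Let $\X_n:=\{X_1,\ldots,X_n\}$ and $\Y_n:=\{Y_1,\ldots,Y_n\}$, and let $\mu_n$ and $\mu_n'$ be their empirical measures. We write $\X_n(S)$ for the number of points of $\X_n$ in $S$, and $\nu(g)$ for $\int g\,d\nu$.

For probability measures $\nu_1,\nu_2$ on $A$, let $W_\infty(\nu_1,\nu_2)$ be the least $r$ for which they have a coupling concentrated on $\{(x,y):\dist(x,y)\le r\}$. The four thresholds that concern us are
\begin{align*}
R_n&:=\max_{x\in A}\dist(x,\X_n),& W_n&:=W_\infty(\mu_n,\mu),\\
D_n&:=\max_{i\le n}\max\{\dist(X_i,\Y_n),\dist(Y_i,\X_n)\},& M_n&:=\min_{\sigma}\max_{i\le n}\dist(X_i,Y_{\sigma(i)}),
\end{align*}
where $\sigma$ runs over the permutations of $\{1,\ldots,n\}$. By Birkhoff's theorem, $M_n=W_\infty(\mu_n,\mu'_n)$. Since $\mu$ has no atoms, $W_n$ is the least $r$ for which $A$ can be partitioned into $n$ sets of measure $1/n$, the $i$th lying within distance $r$ of $X_i$. Clearly
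\begin{equation}\label{trivial}
W_n\ge R_n,\qquad M_n\ge D_n.
\end{equation}
We shall also need the function
\begin{equation}\label{Idef}
I_n(r):=n\int_A\exp(-nm_r(x))\,\mu(dx),
\end{equation}
which approximates the expected number of points of $\Y_n$ with no point of $\X_n$ within distance $r$.

Let $\theta_d$ be the volume of the unit ball in $\R^d$. The letters $c$ and $C$ denote positive finite constants that may change from line to line. Unless we say otherwise they depend only on $A$ and $\mu$.

\section{Equality of thresholds}\label{secmain}

Our two main results say that the inequalities (\ref{trivial}) are asymptotically equalities. Both hold under the assumptions of the previous section.

\begin{theo}\label{thW}
Almost surely, $W_n=R_n$ for all sufficiently large $n$.
\end{theo}

\begin{theo}\label{thM}
We have $\Pr[M_n=D_n]\to1$ as $n\to\infty$.
\end{theo}

\begin{remk}
The condition $d\ge3$ cannot be dropped. In the unit square, $R_n$ and $D_n$ are of order $(\log n/n)^{1/2}$, while $W_n$ and $M_n$ are larger by a factor of order $(\log n)^{1/4}$ \cite{LS}. We do not treat regions with re-entrant corners, or densities that vanish somewhere on $A$.
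\end{remk}

\section{Convergence in distribution}\label{secweak}

Theorem \ref{thW} carries the limit laws of \cite{P23} over to $W_n$. To state them, set
\begin{align*}
c_d&:=\frac1{d!}\Big(\frac{\sqrt\pi\,\Gamma(1+d/2)}{\Gamma((d+1)/2)}\Big)^{d-1},\\
c_{d,1}&:=c_{d-1}\,\theta_d^{2-d-1/d}\,\theta_{d-1}^{2d-3}\,\theta_{d-2}^{1-d}\,(1-1/d)^{d-2+1/d}\,2^{-1+1/d}.
\end{align*}

\begin{coro}\label{corweakW}
Suppose $A\subset\R^d$ has volume $1$ and $\mu$ is uniform. Let $x\in\R$.

(a) If $A$ has $C^2$ boundary, with surface area $|\partial A|$, then
\[
\Pr\Big[\frac{n\theta_dW_n^d}{2}-\Big(1-\frac1d\Big)\log n-\Big(d-2+\frac1d\Big)\log\log n\le x\Big]\to\exp(-c_{d,1}|\partial A|e^{-x}).
\]

(b) If $A=[0,1]^3$, then
\[
\Pr[\pi nW_n^3-\log n-2\log\log n\le x]\to\exp\big(-3\pi^{1/3}e^{-x/3}-\tfrac38\pi^{5/3}e^{-2x/3}\big).
\]
\end{coro}

For two samples a single formula covers all the regions and densities that we consider.

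\begin{theo}\label{thweakM}
If $I_n(r_n)\to z\in(0,\infty)$, then $\Pr[M_n\le r_n]\to e^{-2z}$.
\end{theo}

\begin{coro}\label{corweakM}
Suppose $\mu$ is uniform, and let $x\in\R$.

(a) If $A$ is a closed manifold of volume $1$, then $\Pr[n\theta_dM_n^d-\log n\le x]\to\exp(-2e^{-x})$.

(b) If $A=[0,1]^d$, then
\[
\Pr\Big[2^{2-d}n\theta_dM_n^d-\frac2d\log n+\Big(d-3+\frac2d\Big)\log\log n\le x\Big]\to\exp(-\kappa_de^{-x}),
\]
where
\[
\kappa_d:=2^{d-1}\binom d2\Big(\frac{2^{d-3}}{\theta_{d-1}}\Big)^{d-2}\Big(\frac{d\theta_d}{2^{d-1}}\Big)^{d-3+2/d}.
\]
In particular $\kappa_3=12\pi^{-1/3}$.
\end{coro}

\section{Strong laws of large numbers}\label{secLLN}

Let $f_0:=\min_Af$. For a face $\varphi$ of a convex polytope $A$, let $D(\varphi)$ be its dimension and let $f_\varphi:=\min_\varphi f$. Let $\rho_\varphi$ be the volume of the part of the unit ball that lies in the tangent cone of $A$ at a relative interior point of $\varphi$.

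\begin{coro}\label{corLLN}
Suppose $A\subset\R^d$. The following limits hold almost surely.

(a) If $A$ has $C^2$ boundary and $f_1:=\min_{\partial A}f$, then
\[
\frac{n\theta_dW_n^d}{\log n}\to\max\Big(\frac1{f_0},\frac{2-2/d}{f_1}\Big).
\]

(b) If $A$ is a convex polytope, then
\[
\frac{nW_n^d}{\log n}\to\max\Big(\frac1{\theta_df_0},\ \max_\varphi\frac{D(\varphi)}{d\,\rho_\varphi f_\varphi}\Big),
\]
where $\varphi$ runs over the faces of dimension less than $d$.
\end{coro}

The next result is the sharp form of the theorem of Shor and Yukich. For $n=k^d$, divide $[0,1]^d$ into $n$ equal subcubes, and let $M_n^{\rm grid}$ be the length of the bottleneck matching between $\X_n$ and their centres.

\begin{coro}\label{corgrid}
If $\mu$ is uniform on $[0,1]^d$, then almost surely
\[
\lim_{n\to\infty}\frac{n\theta_dW_n^d}{\log n}=\lim_{n=k^d\to\infty}\frac{n\theta_d(M_n^{\rm grid})^d}{\log n}=\frac{2^{d-1}}d.
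\]
\end{coro}

By Corollary \ref{corweakM}(b), $n\theta_dM_n^d/\log n$ converges in probability to the same constant. To first order, matching two random samples is therefore no harder than matching one sample to a grid.

\section{Strategy of proofs}

Like \cite{LS,SY}, we verify the condition in Hall's marriage theorem. We use the following version, due to Strassen \cite[Theorem 11]{Strassen}.

\begin{lemm}\label{lemStrassen}
Let $\nu_1,\nu_2$ be probability measures on $A$. If $\nu_1(S)\le\nu_2(S^R)$ for all closed $S\subset A$, then $W_\infty(\nu_1,\nu_2)\le R$.
\end{lemm}

The chance that a given set violates this condition is controlled by the next lemma, in which either variable may be deterministic.

\begin{lemm}[Chernoff bound]\label{lemChern}
Let $0<\alpha\le\beta$. Let $U,V$ be independent, each either a non-negative constant or a binomial variable, with $\E U\le\alpha$ and $\E V\ge\beta$. Then for $j\in\{0,1\}$,
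\[
\Pr[U+j\ge V]\le(\beta/\alpha)^{j/2}\exp\big(-(\sqrt\beta-\sqrt\alpha)^2\big).
\]
\end{lemm}

\begin{proof}
For $\lambda\ge0$ we have $\E e^{\lambda U}\le\exp(\alpha(e^\lambda-1))$ and $\E e^{-\lambda V}\le\exp(\beta(e^{-\lambda}-1))$. Apply Markov's inequality with $e^\lambda=\sqrt{\beta/\alpha}$.
\end{proof}

To see what this gives, take unit density in $\R^d$, with $\alpha=n|S|$ and $\beta=n|S^r|$, where $|\cdot|$ is volume. By the Brunn--Minkowski inequality,
\begin{equation}\label{heur}
(\sqrt\beta-\sqrt\alpha)^2\ge n\theta_dr^d\,\psi(t)^2,\qquad \psi(t):=(1+t)^{d/2}-t^{d/2},
\end{equation}
where $t=(|S|/(\theta_dr^d))^{1/d}$. The factor $n\theta_dr^d$ is the exponent in the probability that a ball is empty. When $d=2$ we have $\psi\equiv1$, so discs of all sizes give the same bound. When $d\ge3$, the function $\psi$ increases strictly from $\psi(0)=1$, and the cheapest obstruction is a single uncovered point. The same computation works in a convex cone, which is why boundaries and corners do no harm.

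In Section \ref{seclocal} we turn this into a proof for sets of diameter $O(r)$. For larger sets there are far too many candidates for a union bound. Our main task, carried out in Section \ref{secreduce}, is to dispose of these \emph{without increasing the radius}.

A violation of Hall's condition is a pair of sets separated by a gap. We choose the violation with the smallest gap. If the local condition holds, this gap can have no small isolated part, since such a part could be removed. The gap is then so spread out that the rare places where the sample is irregular make up only a small fraction of it. The mass in the gap consequently exceeds the discrepancy, which is a contradiction. We estimate the discrepancy at large scales by a dyadic decomposition, an idea that goes back to \cite{SY,Lacz}.

\section{Proof of results from Section \ref{secmain}}

\subsection{Geometrical preliminaries}

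Let $\eps\in(0,1)$, and let $\phi$ be a chart at $x_0\in A$ as in the definition of convex corners. After composing $\phi$ with a linear map and shrinking its domain, we may assume two things. First, $\phi$ changes distances by a factor of at most $1+\eps$. Second, the image of $\mu$ has a density on the cone that is within a factor $1+\eps$ of $f(x_0)$. Finitely many such \emph{$\eps$-charts} cover $A$, and every sufficiently small ball centred in $A$ lies in one of them.

Estimates like part (d) of the next lemma, and their use with a diametral pair of points, are familiar from the theory of random geometric graphs \cite{RGG}.

\begin{lemm}\label{lemgeo}
There are constants $c,C,C_P,r_0$, with $C_P\ge1$, such that the following hold for all $x,y\in A$.

(a) If $0<s\le2\diam A$, then $cs^d\le m_s(x)\le Cs^d$. If $0<s\le r\le r_0$, then $m_{r+s}(x)-m_r(x)\le Cr^{d-1}s$.

(b) There is a path in $A$ from $x$ to $y$ of length at most $C\dist(x,y)$.

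(c) For every Lipschitz function $g$ on $A$ and every $s>0$,
\[
\int_{B(x,s)}\int_{B(x,s)}|g(u)-g(v)|\,\mu(du)\mu(dv)\le Cs^{d+1}\int_{B(x,C_Ps)}|\nabla g|\,d\mu.
\]

(d) If $0<r\le r_0$, then
\[
\mu(B(x,r)\cup B(y,r))\ge\min(m_r(x),m_r(y))+cr^{d-1}\min(\dist(x,y),r).
\]
\end{lemm}

\begin{proof}
Use a finite family of $\frac12$-charts. A convex cone $\cK$ contains $u+\cK$ for each $u\in\cK$. This gives the lower bound in (a), and the upper bounds follow from polar coordinates. Part (b) follows from convexity for nearby points, and then from connectedness in general.

For (c), let $\Omega\subset\R^d$ be convex with diameter at most $s$. Integrate the inequality $|g(u)-g(v)|\le s\int_0^1|\nabla g(u+t(v-u))|\,dt$ over $\Omega^2$, changing variables in $v$ if $t\ge1/2$ and in $u$ otherwise. The result is at most $2^ds|\Omega|\int_\Omega|\nabla g|$. This proves (c) for small $s$. For $s$ bounded below, add the estimates along chains of overlapping small balls, and take $C_P$ so large that $B(x,C_Ps)=A$.

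For (d), put $s=\dist(x,y)$. By (a) we may assume $0<s<2r$. It suffices to show that the symmetric difference of the two balls has measure at least $cr^{d-1}s$.

There is a set of unit vectors $u$ at $x$, of spherical measure at least $c$, such that $\exp_x(\rho u)\in A$ for $0\le\rho\le2r$. Indeed, take those $u$ whose image in the chart points into a fixed closed subcone of the interior of $\cK$. If $r_0$ is small, the image of the geodesic then has its velocity in $\cK$ throughout.

Write $y=\exp_x(sv)$. For $z=\exp_x(\rho u)$ we have the standard expansion
\[
\dist(z,y)^2=\rho^2+s^2-2\rho s\langle u,v\rangle+O(\rho^2s^2).
\]
Put $t(u):=s/(2r)-\langle u,v\rangle$. By discarding a thin band of directions, we may assume $|t(u)|\ge c'$ for a constant $c'>0$. If $|\rho-r|\le c''s$, where $c''\le1/4$, then
\[
\dist(z,y)^2-r^2=2rs\,t(u)+O(c''rs)+O(r^3s).
\]
For small $c''$ and $r_0$, the sign of this expression is constant on that interval of values of $\rho$. The sign of $\dist(z,x)-r$ changes at its midpoint. So half of the interval lies in the symmetric difference, and integration over $u$ gives (d).
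\end{proof}

\begin{lemm}[Local Brunn--Minkowski inequality]\label{lemBM}
Given $L\ge1$ and $\eps\in(0,1)$, there exist $L'<\infty$ and $r_1>0$ with the following property. For $x\in A$ and $0<r\le r_1$ there is a point $x^*\in B(x,L'r)$ such that, for every non-empty Borel set $S\subset B(x,Lr)$,
\[
\mu(S^r)^{1/d}\ge\mu(S)^{1/d}+(1-\eps)\,m_r(x^*)^{1/d}.
\]
\end{lemm}

\begin{proof}
Take a finite family of $\eps_1$-charts, with $\eps_1$ to be chosen, and a chart $\phi$ that contains a ball of fixed radius around $x$. Write its cone as $\cK=\{u:\langle a_i,u\rangle\ge0\text{ for all }i\}$, with finitely many unit vectors $a_i$. Let $y=\phi(x)$, and set
\[
\mathcal I:=\{i:\langle a_i,y\rangle\le(2L+1)r\},\qquad \cK':=\{u:\langle a_i,u\rangle\ge0\text{ for all }i\in\mathcal I\}.
\]
The face $\{u\in\cK:\langle a_i,u\rangle=0\text{ for all }i\in\mathcal I\}$ contains $o$, so it is non-empty. By Hoffman's bound \cite{Hoffman}, the distance from a point to a non-empty polyhedron is at most a constant times the largest violation of its defining constraints. Hence this face contains a point $y^*$ with $\|y^*-y\|\le C_{\cK}(2L+1)r$. For small $r$ we may put $x^*:=\phi^{-1}(y^*)$.

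Let $\mathbb B$ be the open unit ball of $\R^d$. If $u\in\phi(S)$ and $w\in\cK'\cap r\mathbb B$, then $u+w\in\cK$. Indeed, the constraints in $\mathcal I$ hold for both summands, and the others have enough slack because $\|u-y\|\le2Lr$. Therefore
\[
\phi(S^r)\supset\phi(S)+\big(\cK'\cap(1+\eps_1)^{-1}r\mathbb B\big).
\]
Also $\cK\subset y^*+\cK'$, so $\phi(B(x^*,r))\subset y^*+(\cK'\cap(1+\eps_1)r\mathbb B)$. The Brunn--Minkowski inequality now gives
\[
\mu(S^r)^{1/d}\ge(1-C\eps_1)\big(\mu(S)^{1/d}+m_r(x^*)^{1/d}\big).
\]
By Lemma \ref{lemgeo}(a), $\mu(S)^{1/d}\le CL\,m_r(x^*)^{1/d}$. So it suffices to take $\eps_1$ to be a small multiple of $\eps/L$.
\end{proof}

For $0<\ell\le2\diam A$, fix a maximal $\ell$-separated subset of $A$, which we call an \emph{$\ell$-net}. Let $\cQ(\ell)$ be the associated Voronoi partition, with ties broken in any Borel way. Its cells have diameter at most $2\ell$ and measure between $c\ell^d$ and $C\ell^d$. For $t\ge1$, a ball of radius $t\ell$ meets at most $Ct^d$ cells. If $\ell>\diam A$, the only cell is $A$.

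\subsection{Isolated points}

From now on $n$ is large, and we write
\[
\Lambda:=\log n,\qquad h=h_n:=(\Lambda/n)^{1/d}.
\]
Call $r$ \emph{admissible} for $n$ if $\Lambda^{-1}\le I_n(r)\le\Lambda^4$. Since $I_n$ is continuous, each value in this range is attained.

By Lemma \ref{lemgeo}(a), $ne^{-Cnr^d}\le I_n(r)\le ne^{-cnr^d}$ for $r\le\diam A$. Also, for $a\ge4$, the probability that some cell of $\cQ(ah/4)$ misses $\X_n$ is at most $Cn\exp(-ca^d\Lambda)$. We can therefore fix a constant $a$ such that
\begin{equation}\label{adm}
2h/a\le r\le ah\quad\text{for all admissible }r,
\end{equation}
and such that, almost surely,
\begin{equation}\label{crude}
R_n\le ah_n/2\quad\text{and}\quad D_n\le ah_n/2\quad\text{for all large }n.
\end{equation}
For admissible $r$ and $k\ge1$, define
\[
J_k:=n^k\int_{A^k}\exp\Big(-n\mu\Big(\bigcup_{i=1}^kB(x_i,r)\Big)\Big)\,\mu(dx_1)\cdots\mu(dx_k).
\]
Let $J_k^*$ be the part of this integral on which the graph joining points at distance less than $2r$ is connected.

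\begin{lemm}\label{lemiso}
Let $r$ be admissible, and write $I=I_n(r)$.

(a) For each fixed $k$, we have $J_k^*=O(I\Lambda^{(1-d)(k-1)})$.

(b) With probability at least $1-C/I$, both $R_n\ge r$ and $D_n\ge r$.

(c) Suppose that every ball of radius $h$ contains at most $b$ terms of a finite sequence $(x_i)$ in $A$. Then $\sum_ie^{-nm_r(x_i)}\le Cb\Lambda^{d-1}I$.
\end{lemm}

\begin{proof}
(a) We have $J_1^*=I$. For $k\ge2$, label the points so that $x_1,x_2$ realize their diameter $s\le2kr$, with $m_r(x_1)\le m_r(x_2)$. By Lemma \ref{lemgeo}(d), the integrand is at most $\exp(-nm_r(x_1)-c_k\Lambda s/h)$, for some $c_k>0$ depending on $k$. Each of the other points lies within distance $s$ of $x_1$. So $J_k^*$ is at most a constant times
\[
I\int_0^\infty(ns^d)^{k-2}e^{-c_k\Lambda s/h}\,ns^{d-1}\,ds=O(I\Lambda^{k-1}\Lambda^{-d(k-1)}).
\]

(b) Let $N$ be the number of $i\le n$ with $\X_n(B(Y_i,r))=0$. Since $m_r\le C\Lambda/n$, we have $\E N=I(1+O(\Lambda^2/n))$. Also $\E[N(N-1)]\le J_2\le I^2+J_2^*$. Hence the variance of $N$ is at most $CI$, and $\Pr[N=0]\le C/I$ by Chebyshev's inequality. If $N>0$, then $R_n\ge r$ and $D_n\ge r$.

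(c) By Lemma \ref{lemgeo}(a), the function $nm_r$ varies by at most $C$ on $B(x_i,h/\Lambda)$. This ball has measure at least $c\Lambda^{1-d}/n$. Thus
\[
e^{-nm_r(x_i)}\le C\Lambda^{d-1}\,n\int_{B(x_i,h/\Lambda)}e^{-nm_r}\,d\mu.
\]
Sum over $i$; each point of $A$ lies in at most $b$ of these balls.
\end{proof}

\subsection{Reduction to sets of small diameter}\label{secreduce}

The aim of this subsection is the following result. The radius in its conclusion is exactly the radius in its hypothesis.

\begin{prop}[Localization]\label{proploc}
There is a constant $L_0$ such that, almost surely, the following holds for all large $n$. Let $\nu\in\{\mu,\mu_n'\}$ and $R\in[h/a,ah]$. Suppose that
\begin{equation}\label{localHall}
\mu_n(S)\le\nu(S^R)\quad\text{and}\quad\nu(S)\le\mu_n(S^R)
\end{equation}
for all non-empty closed $S\subset A$ with $\diam S\le L_0h$. Then $W_\infty(\mu_n,\nu)\le R$.
\end{prop}

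Let $\delta\in(0,1/2)$, $L>1$ and $\eta>0$ be parameters. Put $\ell_0:=\delta h$, and $\ell_j:=2^{j-1}Lh$ for $1\le j\le J$, where $J$ is the first index with $\ell_J>\diam A$. For $0\le j<J$, a \emph{$j$-piece} is a non-empty set $Q\cap Q'$ with $Q\in\cQ(\ell_j)$ and $Q'\in\cQ(\ell_{j+1})$.

Given a probability measure $\nu$, call a $0$-piece $P$ \emph{bad} if $|\nu(P)-\mu(P)|>\eta h^d$. Given also constants $C_1$ and $K$, call $\nu$ \emph{balanced} if:
\begin{itemize}
\item[(B1)] $\nu(B(x,h))\le C_1h^d$ for all $x\in A$;
\item[(B2)] $|\nu(P)-\mu(P)|\le C_1(\ell_jh)^{d/2}$ for every $j\ge1$ and every $j$-piece $P$;
\item[(B3)] no ball of radius $\Lambda h$ meets more than $K$ bad pieces.
\end{itemize}

\begin{lemm}\label{lembal}
There is a constant $C_1$ with the following property. For any $\delta,L,\eta$ there exists $K$ such that, almost surely, $\mu$, $\mu_n$ and $\mu_n'$ are balanced for all large $n$.
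\end{lemm}

\begin{proof}
The measure $\mu$ is balanced once $C_1$ is large. Consider $\mu_n$; the argument for $\mu_n'$ is the same. For (B1) it suffices to bound the mass of each cell of $\cQ(h)$. So (B1) and (B2) together concern $O(n)$ sets.

A $j$-piece with $j\ge1$ has measure at most $C\ell_j^d$, and $\ell_j\ge h$. By Bernstein's inequality, the probability that it violates (B2) is at most
\[
2\exp\Big(-\frac{C_1^2n^2\ell_j^dh^d}{2(C+C_1/3)n\ell_j^d}\Big)\le2n^{-4},
\]
provided $C_1$ is large. This choice does not depend on $\delta$, $L$ or $\eta$. The cells of $\cQ(h)$ are handled in the same way.

For (B3), first replace $\X_n$ by a Poisson process of intensity $n\mu$, still giving mass $1/n$ to each point. Distinct $0$-pieces are then bad independently, each with probability at most $n^{-\gamma}$, for some $\gamma=\gamma(\eta)>0$. There are $O(n\Lambda^{dK})$ ways to choose $K+1$ pieces that meet a common ball of radius $\Lambda h$. The Poisson process has exactly $n$ points with probability at least $1/(e\sqrt n)$. Conditioning on this event, we find that $\mu_n$ violates (B3) with probability $O(n^{3/2}\Lambda^{dK}n^{-\gamma(K+1)})$. This is summable if $K$ is large. The Borel--Cantelli lemma completes the proof.
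\end{proof}

Fix $C_1$. In the rest of this subsection, $c$ and $C$ do not depend on $\delta$, $L$, $\eta$, $K$, or the parameters $k$ and $L_0$ introduced below.

For $G\subset A$, let $N(G)$ be the number of cells of $\cQ(h)$ that meet $G$. Given $k,L_0\ge1$, call $G$ \emph{thick} if
\[
N(G\cap B(x,C_PL_0h))\ge k\quad\text{for all }x\in G.
\]
We shall use the following consequence of Lemma \ref{lemgeo}(b). Suppose $S,T$ are disjoint closed sets, and $G=A\setminus(S\cup T)$. Every path in $A$ from $S$ to $T$ meets $G$, and so
\begin{equation}\label{pure}
\text{if }\dist(x,G)>Cs,\text{ then }B(x,s)\subset S\text{ or }B(x,s)\subset T.
\end{equation}

\begin{lemm}[Discrepancy bound]\label{lemdisc}
Fix the parameters $\delta,L,\eta,K,k,L_0$, and let $n$ be sufficiently large. Let $S,T$ be disjoint closed sets such that $G:=A\setminus(S\cup T)$ is thick. Let $g:A\to[0,1]$ have Lipschitz constant at most $3a/h$, with $g=1$ on $S$ and $g=0$ on $T$. Then for every balanced $\nu$,
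\[
|\nu(g)-\mu(g)|\le Ch^dN(G)\big(\delta+L^{1-d/2}+\eta(L/\delta)^d+K/k\big).
\]
\end{lemm}

\begin{proof}
Write $N=N(G)$. Let $g_j$ be the function equal, on each cell of $\cQ(\ell_j)$, to the $\mu$-average of $g$ over that cell. Then $g_J$ is constant, so
\[
(\nu-\mu)(g)=(\nu-\mu)(g-g_0)+(\nu-\mu)(g_0-g_1)+\sum_{j=1}^{J-1}(\nu-\mu)(g_j-g_{j+1}).
\]

\emph{Small scales.} We have $|g-g_0|\le6a\delta$. By (\ref{pure}), $g-g_0$ vanishes outside $G^{Ch}$, which is covered by $CN$ balls of radius $h$. By (B1), the first term has modulus at most $C\delta h^dN$.

\emph{Intermediate scales.} The function $g_0-g_1$ is constant on each $0$-piece, and has modulus at most $1$. By (\ref{pure}) it vanishes on the pieces that miss $G^{CLh}$. At most $C(L/\delta)^dN$ pieces remain. Those which are not bad contribute at most $\eta h^d$ each, and by (B1) the bad ones contribute at most $Ch^d$ each.

We claim that at most $KN/k$ of the remaining pieces are bad. Let $P$ be such a bad piece. By thickness, there are at least $k$ cells of $\cQ(h)$ that meet $G$ and lie within distance $(CL+C_PL_0)h$ of $P$. For large $n$, (B3) shows that each cell is that close to at most $K$ bad pieces. The claim follows by double counting. Hence the second term has modulus at most $Ch^dN(\eta(L/\delta)^d+K/k)$.

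\emph{Large scales.} The gradient of $g$ vanishes almost everywhere on $S\cup T$, so $\mu(|\nabla g|)\le Ch^{d-1}N$. Let $P=Q\cap Q'$ be a $j$-piece, with $j\ge1$, and let $x_P\in P$. Both cells lie in $B(x_P,5\ell_j)$ and have measure at least $c\ell_j^d$. By Lemma \ref{lemgeo}(c), on $P$ we have
\[
|g_j-g_{j+1}|\le C\ell_j^{1-d}\int_{B(x_P,5C_P\ell_j)}|\nabla g|\,d\mu.
\]
For each $j$, these balls have bounded overlap. Using (B2), we get
\[
|(\nu-\mu)(g_j-g_{j+1})|\le C(\ell_jh)^{d/2}\ell_j^{1-d}h^{d-1}N=C(\ell_j/h)^{1-d/2}h^dN.
\]
Since $d>2$, the sum over $j\ge1$ is at most $CL^{1-d/2}h^dN$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proploc}]
We choose the parameters in the order $\delta,L,\eta,K,k,L_0$, as explained in Steps 2 and 3. Let $n$ be large, and assume that $\nu_1:=\nu$ and $\nu_2:=\mu_n$ are balanced and satisfy (\ref{localHall}). The argument is deterministic from here on.

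Call a pair $(S,T)$ of closed sets a \emph{violation} if
\[
\dist(S,T)\ge R\quad\text{and}\quad\nu_1(S)+\nu_2(T)>1.
\]
Its \emph{gap} is $G:=A\setminus(S\cup T)$. If there is no violation, then taking $T=A\setminus S^R$ shows that the condition of Lemma \ref{lemStrassen} holds, and we are done. Suppose then that a violation exists.

\emph{Step 1: a minimal violation.} Choose a violation for which $N(G)$ is least. Enlarge $T$ to $A\setminus S^R$, and then enlarge $S$ to $A\setminus T^R$. The result is still a violation with $N(G)$ least, and now
\begin{equation}\label{both}
G\subset S^R\cap T^R.
\end{equation}
Both $S$ and $T$ are non-empty, so $G$ is non-empty by connectedness. Define
\[
g(x):=\Big(1-\frac{3\dist(x,S)}R\Big)_+,\qquad \bar g(x):=\min\Big\{1,\Big(3-\frac{3\dist(x,S)}R\Big)_+\Big\}.
\]
Both functions equal $1$ on $S$ and $0$ on $T$, and both have Lipschitz constant at most $3a/h$. Moreover $\bar g\ge g$, with $\bar g-g=1$ where $R/3\le\dist(\cdot,S)\le2R/3$.

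Let $x\in G$. By (\ref{both}) and Lemma \ref{lemgeo}(b), some path from $S$ to $T$ stays within distance $Ch$ of $x$. It passes through a point $y$ with $\dist(y,S)=R/2$, and $\bar g-g=1$ on $B(y,R/6)$. We can choose $cN(G)$ points of $G$ so far apart that the resulting balls are disjoint. Hence there is a constant $c_0>0$, independent of all the parameters, such that
\begin{equation}\label{gain}
\mu(\bar g-g)\ge c_0h^dN(G).
\end{equation}

\emph{Step 2: the gap is thick, if $L_0$ is large enough in terms of $k$.} Put $s:=L_0h$. Suppose that $x\in G$ and $N(G\cap B(x,C_Ps))<k$.

The distances from $x$ to the points of $G\cap B(x,C_Ps)$ lie in fewer than $k$ intervals of length $2h$. If $L_0>14k$, we can therefore choose $\rho\in[s/4,s/2]$ that differs from all these distances by at least $s/(20k)$. Provided $L_0\ge80ak$, every point of the annulus
\[
Z:=\{y\in A:\rho\le\dist(x,y)\le\rho+2R\}
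\]
is then at distance at least $s/(40k)$ from $G$.

If $Z$ met both $S$ and $T$, then by (\ref{pure}) each of $S\cap B(x,s)$ and $T\cap B(x,s)$ would contain a ball of radius $cs/k$. Applying Lemma \ref{lemgeo}(c) to $g$ would give
\[
c(s/k)^{2d}\le Cs^{d+1}\,kh^{d-1},\qquad\text{that is,}\qquad L_0^{d-1}\le Ck^{2d+1}.
\]
We choose $L_0$ so large that this is false. Thus $Z$ misses $S$ or misses $T$. The hypothesis (\ref{localHall}) and the property (\ref{both}) are both symmetric, so we may assume that $Z$ misses $S$.

Let $S_0:=\{y\in S:\dist(x,y)\le\rho\}$. This set is closed, has diameter at most $L_0h$, and is non-empty by (\ref{both}). The set $S':=S\setminus S_0$ is closed and at distance at least $2R$ from $S_0$. Put
\[
T':=T\cup\{y\in A:\dist(y,S_0)\le R\}.
\]
Then $\dist(S',T')\ge R$. Since $S_0^R$ is disjoint from $T$, (\ref{localHall}) gives
\[
\nu_1(S')+\nu_2(T')\ge\nu_1(S)+\nu_2(T)+\nu_2(S_0^R)-\nu_1(S_0)>1.
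\]
So $(S',T')$ is a violation, and its gap is contained in $G$.

By (\ref{both}), any point of $G$ within distance $2h$ of $x$ is within distance $R$ of a point of $S$. That point of $S$ belongs to $S_0$, since $2h+R\le\rho$. The new gap therefore misses the cell of $\cQ(h)$ containing $x$. This contradicts the minimality of $N(G)$, so $G$ is thick.

\emph{Step 3: conclusion.} By (\ref{gain}) and Lemma \ref{lemdisc},
\begin{align*}
\nu_1(S)+\nu_2(T)-1&\le\nu_1(g)-\nu_2(\bar g)\\
&\le-\mu(\bar g-g)+|(\nu_1-\mu)(g)|+|(\nu_2-\mu)(\bar g)|\\
&\le h^dN(G)\big[-c_0+C\big(\delta+L^{1-d/2}+\eta(L/\delta)^d+K/k\big)\big].
\end{align*}
Choose $\delta$ and $L$ so that $C(\delta+L^{1-d/2})<c_0/3$, and then $\eta$ so that $C\eta(L/\delta)^d<c_0/3$. Take $K$ from Lemma \ref{lembal}, choose $k$ so that $CK/k<c_0/3$, and finally take $L_0$ from Step 2. The right side is then negative. So $(S,T)$ is not a violation, which is a contradiction.
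\end{proof}

\subsection{Hall's condition for sets of small diameter}\label{seclocal}

The next result says that, at admissible radii, a set of diameter $O(h)$ can violate Hall's condition only in the most trivial way. The second sample size $p$ is included for the sake of the almost sure statement in Theorem \ref{thW}.

\begin{prop}\label{propsmall}
Fix $L\ge1$. Let $r$ be admissible for $n$, and let $p$ be an integer with $n-n/\Lambda\le p\le n$. Consider the following statements, each asserted for all non-empty closed $S\subset A$ with $\diam S\le Lh$:
\begin{align}
n\mu(S)&\le\max(1,\X_p(S^r)),\label{Ha}\\
\X_n(S)&\le p\,\mu(S^r),\label{Hb}\\
\Y_n(S)&\le\max(1,\X_n(S^r)).\label{Hc}
\end{align}
Each of (\ref{Ha}) and (\ref{Hb}) fails with probability $O(\exp(-c\Lambda^{1-1/d}))$. Statement (\ref{Hc}) fails with probability $O(I_n(r)\Lambda^{1-d/2})$. These bounds are uniform in $r$ and $p$.
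\end{prop}

\begin{proof}
Write $m=m_r$ and $I=I_n(r)$. For $x,y\in A$ let $m(x,y):=\min(m(x),m(y))$, and note that $c\Lambda\le nm\le C\Lambda$. Replacing $n$ by $p$ changes the mean number of points in a set of diameter $O(h)$ by only $O(1)$.

Call $S$ \emph{narrow} if $\diam S\le\eps h$, and \emph{wide} otherwise. Here $\eps\in(0,1/a)$ is a small constant, fixed in Steps 1--3.

\emph{Step 1: narrow sets in (\ref{Hb}).} A narrow set lies in a ball of radius $2\eps h$ centred on one of the $O(n)$ points of an $\eps h$-net. The number of points of $\X_n$ in such a ball has mean at most $C\eps^d\Lambda$, whereas $p\mu(S^r)\ge c\Lambda$. A binomial variable with mean $\lambda$ is at least $u\ge\lambda$ with probability at most $(e\lambda/u)^u$. So for small $\eps$, the chance that a narrow set violates (\ref{Hb}) is $O(n^{-1})$.

\emph{Step 2: narrow sets in (\ref{Ha}).} Suppose a narrow set $S$ violates (\ref{Ha}). Then $\mu(S)>1/n$, so $\diam S\ge ch\Lambda^{-1/d}$. Move the two ends of a diameter of $S$ to the nearest points $x,y$ of an $(h/\Lambda)$-net, and write $\dist(x,y)=th$. For large $n$, the distance $th$ is within a factor $2$ of $\diam S$. Thus $c\Lambda^{-1/d}\le t\le2\eps$, and
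\begin{equation}\label{pairevent}
\X_p\big(B(x,r-h/\Lambda)\cup B(y,r-h/\Lambda)\big)\le\alpha:=C\Lambda t^d.
\end{equation}
By Lemma \ref{lemgeo}(a) and (d), the left side has mean at least $\beta:=nm(x,y)+c\Lambda t-C$. For small $\eps$ we have $\alpha\le\beta$ and
\begin{equation}\label{absorb}
2\sqrt{\alpha\beta}\le C\Lambda t^{d/2}\le c\Lambda t/2,
\end{equation}
because $d/2>1$. By Lemma \ref{lemChern}, the event (\ref{pairevent}) has probability at most
\[
C\big(e^{-nm(x)}+e^{-nm(y)}\big)\exp(-c\Lambda^{1-1/d}).
\]
Each ball of radius $h$ contains $O(\Lambda^d)$ points of the net. By Lemma \ref{lemiso}(c), the sum over all the pairs $(x,y)$ in question is $O(\Lambda^{3d-1}I\exp(-c\Lambda^{1-1/d}))$. Since $I\le\Lambda^4$, this is of the required form.

\emph{Step 3: narrow sets in (\ref{Hc}).} Suppose a narrow set $S$ violates (\ref{Hc}). Then $S\cap\Y_n$ has at least two points. Let $Y_i,Y_j$ realize its diameter $th$, where $t\le\eps$. Let $U$ be the number of other points of $\Y_n$ at distance at most $th$ from $Y_i$, and let $V:=\X_n(B(Y_i,r)\cup B(Y_j,r))$. Then $V<\Y_n(S)\le U+2$, so $U+1\ge V$.

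Given $(Y_i,Y_j)=(x,y)$, the variables $U$ and $V$ are independent binomials. Their means are at most $\alpha:=C\Lambda t^d$ and at least $\beta:=nm(x,y)+c\Lambda t$, respectively. Lemma \ref{lemChern} and (\ref{absorb}) bound the conditional probability that $U+1\ge V$ by
\[
Ct^{-d/2}\big(e^{-nm(x)}+e^{-nm(y)}\big)e^{-c\Lambda t/2}.
\]
Sum over $i,j$, and integrate in polar coordinates. The probability that a narrow set violates (\ref{Hc}) is at most
\[
CI\Lambda\int_0^\infty t^{d/2-1}e^{-c\Lambda t/2}\,dt=O(I\Lambda^{1-d/2}).
\]

\emph{Step 4: wide sets.} Let $\delta\in(0,1/(4a))$ be a small constant, and put $r':=r-2\delta h$. For a wide set $S$, let $\tS$ be the union of the cells of $\cQ(\delta h)$ that meet $S$. Then $S\subset\tS$ and $\tS^{r'}\subset S^r$. Put
\[
\alpha:=n\mu(\tS),\qquad\beta:=p\,\mu(\tS^{r'}).
\]
If $S$ violates (\ref{Ha}), (\ref{Hb}) or (\ref{Hc}), then $U\ge V$, where the pair $(U,V)$ is, respectively,
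\[
(\alpha,\X_p(\tS^{r'})),\qquad(\X_n(\tS),\beta),\qquad(\Y_n(\tS),\X_n(\tS^{r'})).
\]

We claim that $\delta$ can be chosen so that the following holds, for some constant $\gamma>0$ and all large $n$. To each such $\tS$ we can assign a point $x^*$, at distance $O(h)$ from $\tS$, such that
\begin{equation}\label{claim}
\beta\ge\alpha\quad\text{and}\quad(\sqrt\beta-\sqrt\alpha)^2\ge nm(x^*)+\gamma\Lambda.
\end{equation}

Suppose first that $\alpha\le\eps_1\Lambda$, where $\eps_1$ is another small constant. Choose $x,y\in\tS$ at distance at least $\eps h$, and let $x^*$ be the one with the smaller value of $m$. By Lemma \ref{lemgeo}(a) and (d), if $\delta$ is small compared with $\eps$, then $\beta\ge\beta_0:=nm(x^*)+c\eps\Lambda$. For small $\eps_1$ we have $\alpha\le\beta_0$, and
\[
(\sqrt\beta-\sqrt\alpha)^2\ge\beta_0-2\sqrt{\alpha\beta_0}\ge nm(x^*)+(c\eps-C\sqrt{\eps_1})\Lambda.
\]
Fix $\eps_1$ so small that this gives (\ref{claim}).

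Now suppose that $\alpha>\eps_1\Lambda$. The set $\tS$ lies in a ball of radius $2a(L+2)r'$. Apply Lemma \ref{lemBM} at radius $r'$, with $\delta$ as the error parameter, and let $x^*$ be the point it provides. With $w:=(1-\delta)^d\,nm_{r'}(x^*)$, we obtain
\[
n\mu(\tS^{r'})\ge(\alpha^{1/d}+w^{1/d})^d.
\]
Therefore $\beta\ge\alpha$ for large $n$. With $\psi$ as in (\ref{heur}), we also get
\[
(\sqrt\beta-\sqrt\alpha)^2\ge w\,\psi\big((\alpha/w)^{1/d}\big)^2-O(1).
\]
Here $\alpha/w\ge c\eps_1$. Since $\psi$ increases strictly from $\psi(0)=1$, the factor multiplying $w$ is at least $1+\gamma_1$, where $\gamma_1>0$ does not depend on $\delta$. By Lemma \ref{lemgeo}(a), $w\ge(1-C\delta)nm(x^*)$. Taking $\delta$ small proves (\ref{claim}) in this case too.

With $\delta$ fixed, each ball of radius $h$ contains the point $x^*$ for only $O(1)$ of the sets $\tS$. By Lemma \ref{lemChern}, (\ref{claim}) and Lemma \ref{lemiso}(c), the probability that some wide set violates one of the three statements is at most
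\[
3n^{-\gamma}\sum_{\tS}e^{-nm(x^*)}=O(n^{-\gamma}\Lambda^{d-1}I).
\]
This is smaller than both of the stated bounds.
\end{proof}

\subsection{Proof of Theorems \ref{thW} and \ref{thM}}

\begin{proof}[Proof of Theorem \ref{thW}]
We pass to a subsequence, as in \cite{RGG,P23}. Let $n_j:=\lfloor\exp(j^{1/3})\rfloor$. For large $j$, take $p=n_j$ and $n=n_{j+1}$, so that $n-p\le n/\log n$. Choose $r$ with $I_n(r)=(\log n)^4$.

By Lemma \ref{lemiso}(b), $\Pr[R_n<r]=O(j^{-4/3})$. The probability that (\ref{Ha}) or (\ref{Hb}) fails, with $L=2L_0$, is also summable in $j$. So almost surely, for all large $j$, we have $R_n\ge r$ together with (\ref{Ha}) and (\ref{Hb}). We may also assume that (\ref{crude}) and the conclusion of Proposition \ref{proploc} hold for every sample size from $p$ onwards.

Let $p\le q\le n$, and let $R\in(R_q,ah_q]$. This interval is non-empty by (\ref{crude}). Since $h_q\le2h_n$, (\ref{adm}) gives
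\[
R>R_q\ge R_n\ge r\ge h_q/a.
\]
Let $S$ be non-empty and closed, with $\diam S\le L_0h_q$. Since $R>R_q$, we have $\X_q(S^R)\ge1$. Therefore
\[
q\mu(S)\le n\mu(S)\le\max(1,\X_p(S^r))\le\X_q(S^R)
\]
and
\[
\X_q(S)\le\X_n(S)\le p\mu(S^r)\le q\mu(S^R).
\]
By Proposition \ref{proploc}, $W_q\le R$. Letting $R\downarrow R_q$ and using (\ref{trivial}), we obtain $W_q=R_q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thM}]
Choose $r$ with $I_n(r)=\log\Lambda$. By Lemma \ref{lemiso}(b) and (\ref{crude}), with probability tending to one we have $r\le D_n\le ah/2$. Since $d\ge3$, we have $\Lambda^{1-d/2}\log\Lambda\to0$. So with probability tending to one, (\ref{Hc}) holds with $L=L_0$, and so does the same statement with the two samples exchanged.

On these events, let $R\in(D_n,ah]$, and let $S$ be closed with $\diam S\le L_0h$. If $\Y_n(S)\ge1$, then $\X_n(S^R)\ge1$ because $R>D_n$. Hence (\ref{Hc}) gives $\Y_n(S)\le\X_n(S^R)$, and this inequality is trivial if $\Y_n(S)=0$. Likewise $\X_n(S)\le\Y_n(S^R)$.

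By Proposition \ref{proploc}, outside a further event of vanishing probability, $M_n\le R$ for all such $R$. Together with (\ref{trivial}), this gives $M_n=D_n$.
\end{proof}

\section{Proof of results from Sections \ref{secweak} and \ref{secLLN}}

\begin{proof}[Proof of Corollaries \ref{corweakW}, \ref{corLLN} and \ref{corgrid}]
With $R_n$ in place of $W_n$, Corollary \ref{corweakW} is given by Theorems 3.1 and 3.3 of \cite{P23}. For part (b), note that the cube has $12$ edges, each of angle $\pi/2$, and $6$ faces. With the same replacement, Corollary \ref{corLLN} is given by Theorems 4.1 and 4.2 of \cite{P23}. Theorem \ref{thW} transfers these results to $W_n$.

For a $p$-dimensional face of the cube we have $\rho_\varphi=2^{p-d}\theta_d$. The maximum of $2^{d-p}p/d$ over $0\le p\le d$ is $2^{d-1}/d$, attained at $p=1$ and $p=2$. This gives the first limit in Corollary \ref{corgrid}. The uniform measure on the grid is within $W_\infty$-distance $\sqrt d\,n^{-1/d}$ of $\mu$. Hence $|M_n^{\rm grid}-W_n|=o(h_n)$, and the second limit follows.
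\end{proof}

\begin{proof}[Proof of Theorem \ref{thweakM}]
The radius $r=r_n$ is admissible for large $n$. Let $N_X$ be the number of points of $\X_n$ at distance at least $r$ from $\Y_n$, and define $N_Y$ symmetrically. Since $\Pr[D_n=r]=0$, Theorem \ref{thM} gives
\[
\Pr[M_n\le r]=\Pr[N_X=N_Y=0]+o(1).
\]
It therefore suffices to show that the joint factorial moment $\E[(N_X)_k(N_Y)_l]$ tends to $z^{k+l}$, for all $k,l\ge0$. For then $N_X$ and $N_Y$ converge in distribution to independent Poisson variables with mean $z$.

Condition on the positions $x_1,\ldots,x_k$ and $y_1,\ldots,y_l$ of the chosen points. If $\dist(x_i,y_j)<r$ for some $i,j$, they cannot all be isolated. Otherwise, they are all isolated with probability
\[
(1+o(1))\exp\Big(-n\mu\Big(\bigcup_iB(x_i,r)\Big)-n\mu\Big(\bigcup_jB(y_j,r)\Big)\Big),
\]
uniformly in the positions. So the moment is at most $(1+o(1))J_kJ_l$, where $J_0:=1$.

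Split the integral $J_k$ according to the components of the graph used to define $J_k^*$. Balls from different components are disjoint. Hence $J_k$ is at most the sum, over partitions of $\{1,\ldots,k\}$, of the products $\prod_bJ^*_{|b|}$ over the blocks $b$. By Lemma \ref{lemiso}(a), $J_k\le z^k+o(1)$.

For a lower bound, keep only the positions that are pairwise at least $2r$ apart. The exponential then factorizes. Since
\[
\sup_{x\in A}\ n\int_{B(x,2r)}e^{-nm_r}\,d\mu\le C\Lambda n^{-c}\to0,
\]
these positions contribute $z^{k+l}-o(1)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corweakM}]
(a) Here $m_r=\theta_dr^d(1+O(r^2))$ uniformly. If $n\theta_dr^d=\Lambda+x$, then $I_n(r)\to e^{-x}$, and Theorem \ref{thweakM} applies.

(b) Define $r$ by
\[
2^{2-d}n\theta_dr^d=\frac2d\Lambda-\Big(d-3+\frac2d\Big)\log\Lambda+x.
\]
Consider a point of the cube that is within distance $r$ of exactly $q$ facets. Let its distances from them be $t_1,\ldots,t_q$, with sum $t$. At this point,
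\[
m_r=2^{-q}\theta_dr^d+2^{1-q}\theta_{d-1}r^{d-1}t+O(r^{d-2}t^2),\qquad m_r\ge2^{-q}\theta_dr^d+cr^{d-1}t.
\]
Rescale each $t_i$ by $nr^{d-1}$, and use dominated convergence. The contribution of all such points to $I_n(r)$ is asymptotic to
\begin{equation}\label{faces}
2^q\binom dq\,n\exp(-2^{-q}n\theta_dr^d)\,\big(2^{1-q}\theta_{d-1}nr^{d-1}\big)^{-q}.
\end{equation}
Put $p=d-q$. Up to powers of $\Lambda$, the expression (\ref{faces}) is $n^{(p-2^{p-1})/d}$, so it tends to zero unless $p\in\{1,2\}$. For $p=1$ it is $O(\Lambda^{(1-d)/2})$. For $p=2$, we use $nr^d\sim2^{d-1}\Lambda/(d\theta_d)$ to find that it converges to $\kappa_de^{-x}/2$. Thus $I_n(r)\to\kappa_de^{-x}/2$, and the result follows from Theorem \ref{thweakM}.
\end{proof}

\end{document}
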